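\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\K}{\mathrm{K}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\begin{center}
{\Large On the independence of perforation from real and stable rank\\ for simple $C^*$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is an old question whether a simple $C^*$-algebra of real rank zero and stable rank one must have a weakly unperforated $\K_0$-group. We give a counterexample which is unital, separable and quasidiagonal and has a unique tracial state. We also show that every countable ordered abelian group with order unit embeds, as an ordered group, in the $\K_0$-group of a separable $C^*$-algebra of real rank zero and stable rank one. In the nuclear setting we construct a simple AH algebra with stable rank one, a unique tracial state and perforated $\K_0$-group.
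\end{abstract}

\section{Introduction}

A unital $C^*$-algebra has stable rank one if its invertible elements are dense [12]. It has real rank zero if its invertible self-adjoint elements are dense among the self-adjoint ones [5]. When both conditions hold, projections have cancellation and $\K_0$ is a Riesz group [3, 19]. The question has remained whether, for simple algebras, these conditions also force $\K_0$ to be \emph{weakly unperforated}, in the sense that $ng\in\K_0^+\setminus\{0\}$ for some $n\ge1$ implies $g\in\K_0^+$.

The answer is positive for AH algebras with slow dimension growth [4] and for $\mathcal Z$-stable algebras [7]. The Riesz property alone does not decide the matter, since perforated simple Riesz groups exist [18]. The question belongs to the circle of realisation and comparison problems for real rank zero recently discussed in [1]. Our main result answers it.

\begin{thm}
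There is a simple, unital, separable, quasidiagonal $C^*$-algebra $B$ with real rank zero, stable rank one and a unique tracial state, and an element $g\in\K_0B$, such that
\[
g\notin(\K_0B)^+\qquad\text{and}\qquad 2g\in(\K_0B)^+\setminus\{0\}.
\]
\end{thm}

In particular, cancellation and Riesz decomposition together do not imply that traces determine the strict order on projections. If simplicity is not required, every kind of perforation occurs.

\begin{thm}
Let $(G,G^+,u)$ be a countable partially ordered abelian group with order unit. There are a separable unital $C^*$-algebra $D$ of real rank zero and stable rank one and a homomorphism $\iota:G\to\K_0D$ such that $\iota(u)=[1]$, and $\iota(x)\ge0$ if and only if $x\in G^+$.
\end{thm}

We do not obtain nuclearity in these two theorems. We do obtain it if real rank zero is dropped from Theorem 1.1.

\begin{thm}
There is a simple unital AH algebra $A$ with stable rank one and a unique tracial state, and an element $g\in\K_0A$ which is not positive although $2g$ is positive and non-zero. In particular, $A$ is not $\mathcal Z$-stable.
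\end{thm}

For comparison, Villadsen's algebras of the first type [16] have stable rank one and perforation, but many traces. Those of the second type [17] have a unique trace, but higher stable rank. Niu [10] showed that a simple AH algebra with diagonal maps and a unique trace has strict comparison.

Our starting point is the paper [15], in which Toms separated stable rank from ordered $\K$-theory. There, as in [17], an Euler class obstruction lives on one summand of each connecting map. It survives because the point evaluations needed for simplicity are twisted by line bundles. Toms retained the obstruction in the stable rank and removed it from $\K_0$. The title of the present paper refers to the opposite separation: we retain it in $\K_0$ and remove it from both ranks.

For Theorem 1.3 we use twisted point evaluations literally, together with a variant of the stable rank arguments of [6, 13]. For Theorem 1.1 we use a free version of them, and we also adjoin freely the projections and unitaries that the two rank conditions demand. The main point, Lemma 4.1, determines how such an adjunction can change the order on $\K_0$. It is an analytic relative of Bergman's results on universal ring constructions [2]. Its proof combines Higman's linearisation trick [9] with a separation argument of the kind familiar from the S-lemma [11] and from noncommutative Positivstellens\"atze [8].

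Section 2 collects the background. The inductive systems are built in Section 3, and their properties are verified in Section 4.

\section{Background and essential results}

Homomorphisms of $C^*$-algebras are unital. A \emph{representation} always means a unital representation on a finite-dimensional Hilbert space $V$. We use the same letter for a matrix over the algebra and for the operator it induces between powers of $V$. An algebra is RFD if its representations separate its points.

We use the following standard facts; see [3, 5, 12]. A class $[q]-[p]$ in $\K_0$ is positive if and only if $p\oplus1_m\precsim q\oplus1_m$ for some $m$. A class is positive in an inductive limit if and only if it is positive at some finite stage. Stable rank one implies cancellation of projections. Real rank zero and stable rank one pass to matrix algebras and to full corners.

\begin{lem}
Let $p,q$ be projections over an RFD algebra $C$, and let $S=qSp$ be a matrix over $C$. Suppose that there is $\kappa>0$ with $\|S\xi\|\ge\kappa\|\xi\|$ in every representation and for every $\xi$ in the range of $p$. Then $p\precsim q$.
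\end{lem}

\begin{proof}
We have $S^*S\ge\kappa^2p$. Taking the inverse in the corner of $p$, the partial isometry $S(S^*S)^{-1/2}$ implements the subequivalence.
\end{proof}

\begin{lem}
Let $W$ be a finite-dimensional real vector space and $\mathcal C\subseteq\mathbb R\times W$ a convex cone containing $0$. Suppose that the projection $W_0$ of $\mathcal C$ to $W$ satisfies $W_0=-W_0$, and that $(t,0)\in\mathcal C$ implies $t\ge0$. Then there is a linear functional $\lambda$ on $W$ with $t+\lambda(w)\ge0$ for all $(t,w)\in\mathcal C$.
\end{lem}

\begin{proof}
The set $W_0$ is a subspace. If $(t,w)$ and $(t',-w)$ lie in $\mathcal C$, then $t+t'\ge0$. Hence $v(w)=\inf\{t:(t,w)\in\mathcal C\}$ is a finite sublinear function on $W_0$. By the Hahn--Banach theorem it dominates a linear functional $-\lambda$, which we extend to $W$.
\end{proof}

Call a homomorphism $\phi:C\to C'$ \emph{halving} if there is a tracial state $\tau_0$ on $C$ such that, for each tracial state $\tau$ on $C'$, one has $\tau\phi=\frac12(\tau_0+\tau')$ for some tracial state $\tau'$ on $C$.

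\begin{lem}
Suppose that every algebra of an inductive sequence $(C_n,\phi_n)$ has a tracial state, and that infinitely many $\phi_n$ are halving. Then the limit has exactly one tracial state.
\end{lem}

\begin{proof}
Existence follows from compactness. Fix $n$, and let $d_m$ be the norm diameter of the set of tracial states on $C_n$ induced from $C_m$. Then $d_{m+1}\le d_m$ always, and $d_{m+1}\le d_m/2$ when $\phi_m$ is halving. So $d_m\to0$.
\end{proof}

We now describe the obstruction. Let $Y$ be a connected finite complex and $E$ a non-zero complex vector bundle over $Y$. The algebra $\End(E)$ of continuous endomorphisms has ordered $\K_0$-group $\K^0(Y)$. For $h\in\K^0(Y)$ put
\[
\ex(h)=\max\{j:c_j(h)\ne0\text{ in }H^{2j}(Y;\mathbb Q)\}-\rk h .
\]
If $h$ is the class of a bundle then $\ex(h)\le0$, with equality exactly when its rational Euler class is non-zero. By the Whitney and K\"unneth formulas, on a product $Y\times Y'$ we have
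\begin{equation}
\ex(\mathrm{pr}^*h+\mathrm{pr}'^*h')=\ex(h)+\ex(h').
\end{equation}

Following [16], let $\xi_1,\xi_2$ be the pull-backs of the Hopf bundle to $S^2\times S^2$, and let $\theta$ be the trivial line bundle. Put
\[
C_1=\End(\theta\oplus\xi_1\oplus\xi_2),\qquad g_1=[\xi_1\oplus\xi_2]-[\theta].
\]
The Euler class of $\xi_1\oplus\xi_2$ is non-zero, so $\ex(g_1)=1$ and $g_1$ is not positive. Since $\xi_i\oplus\xi_i\cong\theta\oplus\xi_i^{\otimes2}$, the class $2g_1=[\xi_1^{\otimes2}]+[\xi_2^{\otimes2}]$ is positive. Every tracial state of $C_1$ takes the value $1/3$ on $g_1$.

\section{The construction of $B$ and $A$}

\subsection*{Adjoining an operator}

Let $C$ be a separable RFD algebra. We consider two kinds of data. Each determines a class of \emph{allowed pairs} $(\pi,z)$, where $\pi$ is a representation of $C$ on a space $V$ and $z$ is an operator on $V$.

\medskip\noindent\textbf{(P)} The data are a self-adjoint $a\in C$ and $\varepsilon>0$. Let $V_+$ and $V_-$ be the spectral subspaces of $a$ for $[\varepsilon,\infty)$ and $(-\infty,-\varepsilon]$. The pair is allowed if $z$ is an orthogonal projection which is the identity on $V_+$ and zero on $V_-$.

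\medskip\noindent\textbf{(U)} The data are projections $e,f\in C$ and a contraction $c=fce\in C$. We assume that every representation is a summand of a \emph{balanced} one, meaning one in which $e$ and $f$ have equal rank. Put
\[
V_e=\{v\in eV:c^*cv=v\},\qquad V_f=\{v\in fV:cc^*v=v\}.
\]
Then $c$ maps $V_e$ isometrically onto $V_f$, and maps $eV\ominus V_e$ into $fV\ominus V_f$; the symmetric statements hold for $c^*$. The pair is allowed if $z^*z=e$, $zz^*=f$, and $z=c$ on $V_e$.

\medskip
In either case, form the direct sum of all allowed pairs, one from each unitary equivalence class. Let $C\langle z\rangle$ be the $C^*$-algebra generated by the resulting image of $C$ and the resulting operator $z$. It is separable and RFD. Every representation of $C$ is a summand of one occurring in an allowed pair, so $C\to C\langle z\rangle$ is injective.

\subsection*{The system for $B$}

We use three operations on a separable RFD algebra $C$.

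\medskip\noindent\textbf{(R)} Given a self-adjoint $a\in C$ and $\varepsilon>0$, pass to $C\langle z\rangle$ for the data (P).

\medskip\noindent\textbf{(S)} Given $x\in C$ and $\varepsilon>0$, pass to $C\langle z\rangle$ for the data (U) with $e=f=1$ and $c=x\max(|x|,\varepsilon)^{-1}$.

\medskip\noindent\textbf{(L)} Given a non-zero $b\in C$, choose a representation $\sigma:C\to\mathrm M_r$ with $\sigma(b)\ne0$. Embed $C$ in $C\oplus\mathrm M_r$ by $x\mapsto(x,\sigma(x))$. Then pass to $(C\oplus\mathrm M_r)\langle z\rangle$ for the data (U) with $e=(1,0)$, $f=(0,1)$ and $c=0$. Any representation can be balanced by adding representations of the two summands.

\medskip
Operation (L) is the free counterpart of a twisted point evaluation.

Start with $B_1=C_1$. Whenever an algebra $B_n$ has been constructed, attach to it the following countably many tasks:
\begin{itemize}
\item (R), for $a$ in a countable dense set of self-adjoint elements and $\varepsilon=1,\frac12,\frac13,\dots$;
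\item (S), for $x$ in a countable dense set and $\varepsilon=1,\frac12,\frac13,\dots$;
\item (L), for $b=(h-\frac12)_+$, where $h$ runs through a countable dense set of positive elements of norm one.
\end{itemize}
Obtain $B_{n+1}$ from $B_n$ by performing one outstanding task on the image in $B_n$ of the element concerned. By a diagonal enumeration, arrange that every task is eventually performed and that (L) is performed infinitely often. Let $B$ be the limit.

\subsection*{The system for $A$}

Start with $A_1=C_1$. Suppose that $A_n=\End(E)$, where $E$ lies over a connected closed manifold $Y$. Let $d$ be the rank of the image $g_n$ of $g_1$. We use two operations.

\medskip\noindent\textbf{(T)} Given a non-zero $b\in A_n$, choose $y\in Y$ with $b(y)\ne0$. Let $\xi$ be the tautological line bundle over $\mathbb{CP}^d$. Over $Y\times\mathbb{CP}^d$, put
\[
A_{n+1}=\End\bigl(E\oplus(E_y\otimes\xi)\bigr),\qquad \phi_n(a)=a\oplus(a(y)\otimes1),
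\]
where pull-backs are suppressed. This is the twisted point evaluation of [15, 17].

\medskip\noindent\textbf{(C)} Given $x\in A_n$, do nothing if $x$ is invertible. Otherwise choose $y\in Y$ with $x(y)$ singular, and $m$ such that $E$ embeds in the trivial bundle of rank $m$. Put $k=md+1$. Let $E_i$ and $a_i$ denote the pull-backs of $E$ and $a\in A_n$ along the $i$th projection $Y^k\to Y$. Put
\[
A_{n+1}=\End\bigl(E_1\oplus\dots\oplus E_k\oplus(E_y\otimes\mathbb C^m)\bigr),\quad
\phi_n(a)=a_1\oplus\dots\oplus a_k\oplus(a(y)\otimes1).
\]

Schedule these operations as before, with (C) in place of (S), (T) in place of (L), and no task (R). Let $A$ be the limit. In both systems all connecting maps are injective.

\section{The main results}

We first control the order on $\K_0$ under an adjunction (Lemma 4.1). Theorem 1.1 then follows from Lemmas 4.2--4.4, and Theorem 1.3 from Lemmas 4.3--4.5. Theorem 1.2 is proved last.

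\begin{lem}
Let $C$ be separable and RFD, and suppose that $h\in\K_0C$ becomes positive in $\K_0(C\langle z\rangle)$. In case {\rm(P)}, $h\ge0$. In case {\rm(U)}, $h+j([f]-[e])\ge0$ for some $j\in\mathbb Z$.
\end{lem}

\begin{proof}
\emph{Step 1: linearisation.} Write $h=[q]-[p]$ with $p,q$ projections over $C$. After adding an identity matrix to both, there is a matrix $v$ over $C\langle z\rangle$ with $v^*v=p$ and $vv^*\le q$. Choose $w=qwp$ within $\frac12$ of $v$ whose entries are polynomials in $z$, $z^*$ and elements of $C$. For every allowed pair and every $\xi$ in the range of $p$, we have $\|w\xi\|\ge\frac12\|\xi\|$.

Write the entries of $w$ as sums of monomials. List all occurrences of $z$ or $z^*$ as $z_1,\dots,z_n$, so that within each monomial the indices increase from right to left. In case (P) put $e_i=1$. In case (U) put $e_i=e$ if $z_i=z$, and $e_i=f$ if $z_i=z^*$. In the computation of $w\xi$, let $\eta_i\in e_iV$ be the vector to which $z_i$ is applied, and put $\zeta_i=z_i\eta_i$. Then
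\[
\eta=\alpha\xi+\beta\zeta,\qquad w\xi=\gamma\xi+\delta\zeta
\]
for matrices $\alpha,\beta,\gamma,\delta$ over $C$ which do not depend on the allowed pair. Here $\beta$ is strictly lower triangular, the $i$th rows of $\alpha$ and $\beta$ are fixed by left multiplication by $e_i$, and $\gamma=q\gamma$, $\delta=q\delta$.

Now take any representation of $C$, and regard $\eta,\zeta$ as functions of independent variables $x,y\in V^n$, as follows.
\begin{itemize}
\item In case (P), $\eta_i=x_i+y_i$ and $\zeta_i=x_i$.
\item In case (U), require $x_i\in eV$ and $y_i\in fV$. Put $(\eta_i,\zeta_i)=(x_i,y_i)$ if $z_i=z$, and $(\eta_i,\zeta_i)=(y_i,x_i)$ if $z_i=z^*$.
\end{itemize}
The formula
\[
T(\xi,x,y)=(\gamma\xi+\delta\zeta,\ \eta-\alpha\xi-\beta\zeta)
\]
defines a matrix $T$ over $C$, with values in the range of $q\oplus e_1\oplus\dots\oplus e_n$.

Given an allowed $z$, say that $(x,y)$ \emph{belongs to} $z$ if $\zeta_i=z_i\eta_i$ for all $i$. In case (P) this means $zx_i=x_i$ and $zy_i=0$. In case (U) it means $zx_i=y_i$. We claim that there is a constant $\kappa>0$ such that
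\begin{equation}
\|T(\xi,x,y)\|\ge\kappa\|(\xi,x,y)\|\quad\text{whenever $(x,y)$ belongs to an allowed $z$.}
\end{equation}
Indeed, let $\Delta=\operatorname{diag}(z_i)$ and $T(\xi,x,y)=(\omega,\rho)$. Since $\beta\Delta$ is strictly lower triangular, $1-\beta\Delta$ has an inverse of norm at most $\sum_{i<n}\|\beta\|^i$. Moreover,
\[
\eta=(1-\beta\Delta)^{-1}(\alpha\xi+\rho),\qquad
w\xi=\omega-\delta\Delta(1-\beta\Delta)^{-1}\rho .
\]
The second formula bounds $\|\xi\|$ by a constant multiple of $\|(\omega,\rho)\|$, and the first then bounds $\|\eta\|$. Since $\|(x,y)\|\le\sqrt2\|\eta\|$, the claim follows.

\medskip\noindent\emph{Step 2: Gram matrices.} We define \emph{admissible} pairs $(x,y)$ and a matrix $\Gamma(x,y)$, with two properties.
\begin{enumerate}
\item[(a)] If $(x,y)$ is admissible and $\Gamma(x,y)=0$, then, after adding a summand to the representation, $(x,y)$ belongs to an allowed $z$.
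\item[(b)] The set of values of $\Gamma$ on admissible pairs, taken over all representations, is invariant under change of sign.
\end{enumerate}

In case (P), call $(x,y)$ admissible if $x_i\perp V_-$ and $y_i\perp V_+$ for all $i$, and put
\[
\Gamma(x,y)=(\langle x_i,y_j\rangle)_{ij}.
\]
If this matrix vanishes, then $V_++\operatorname{span}\{x_i\}$ is orthogonal to $V_-+\operatorname{span}\{y_j\}$. The projection onto the first of these spaces is the $z$ required in (a). For (b), replace $y$ by $-y$.

In case (U), write $x_i=x_i^0+x_i^1$ and $y_i=y_i^0+y_i^1$, where $x_i^0\in V_e$, $y_i^0\in V_f$, and $x_i^1,y_i^1$ are orthogonal to these subspaces. Call $(x,y)$ admissible if $y_i^0=cx_i^0$ for all $i$. For such a pair put
\[
\Gamma(x,y)=(\langle x_i,x_j\rangle-\langle y_i,y_j\rangle)_{ij}
=(\langle x_i^1,x_j^1\rangle-\langle y_i^1,y_j^1\rangle)_{ij}.
\]
After adding a summand we may assume that the representation is balanced. Then $eV\ominus V_e$ and $fV\ominus V_f$ have equal dimension. If $\Gamma=0$, some unitary between these spaces sends each $x_i^1$ to $y_i^1$. Together with $c|_{V_e}$ it gives the $z$ required in (a). For (b), take any unitary $U$ between the two spaces and replace $(x_i^1,y_i^1)$ by $(U^*y_i^1,Ux_i^1)$.

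\medskip\noindent\emph{Step 3: a multiplier.} Let $\mathcal C$ be the set of all points
\[
\bigl(\|T(\xi,x,y)\|^2-\kappa^2\|(\xi,x,y)\|^2,\ \Gamma(x,y)\bigr),
\]
taken over all representations of $C$, all $\xi$ in the range of $p$, and all admissible $(x,y)$. Scaling vectors and forming direct sums of representations shows that $\mathcal C$ is a convex cone. By (2), (a) and (b), it satisfies the hypotheses of Lemma 2.2. Hence there is a real linear functional $\lambda$ such that, in every representation of $C$,
\begin{equation}
\|T(\xi,x,y)\|\ge\kappa\|(\xi,x,y)\|
\quad\text{if $(x,y)$ is admissible and $\lambda(\Gamma(x,y))\le0$.}
\end{equation}

\medskip\noindent\emph{Step 4: eliminating $z$.} In case (P), we have $\lambda(\Gamma(x,y))=\operatorname{Re}\langle x,My\rangle$ for a scalar $n\times n$ matrix $M$. Write $M=RZ$ with $R\ge0$ and $Z$ unitary. Choose continuous functions $s,t:\mathbb R\to[0,1]$ with $s^2+t^2=1$, such that $s=0$ on $(-\infty,-\varepsilon]$ and $t=0$ on $[\varepsilon,\infty)$. For $\nu\in V^n$ put
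\[
x=s(a)\nu,\qquad y=-Z^*t(a)\nu .
\]
This pair is admissible, and $\|(x,y)\|=\|\nu\|$. Scalar matrices commute with functions of $a$, so
\[
\langle x,My\rangle=-\langle\nu,(R\otimes s(a)t(a))\nu\rangle\le0 .
\]
The map $(\xi,\nu)\mapsto T(\xi,x,y)$ is given by a matrix over $C$, and by (3) it is bounded below by $\kappa$. Lemma 2.1 gives $p\oplus1_n\precsim q\oplus1_n$, so $h\ge0$.

In case (U), we have $\lambda(\Gamma(x,y))=\langle Hx,x\rangle-\langle Hy,y\rangle$ for a scalar Hermitian matrix $H$. Admissibility is preserved by a scalar unitary change of the $n$ coordinates. We therefore use coordinates in which $H$ is diagonal, with its first $k$ entries non-negative and the rest negative. For $i\le k$, let $y_i\in fV$ be arbitrary and put $x_i=c^*y_i$. For $i>k$, let $x_i\in eV$ be arbitrary and put $y_i=cx_i$.

These pairs are admissible. Since $c$ is a contraction,
\[
\lambda(\Gamma(x,y))=\sum_iH_{ii}(\|x_i\|^2-\|y_i\|^2)\le0 .
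\]
The substitution is given by a matrix over $C$ and does not decrease norms. By (3) and Lemma 2.1,
\[
[p]+k[f]+(n-k)[e]\le[q]+\sum_i[e_i].
\]
If $l$ of the $e_i$ come from occurrences of $z^*$, this reads $h+(l-k)([f]-[e])\ge0$.
\end{proof}

\begin{lem}
The algebra $B$ is quasidiagonal, and has real rank zero and stable rank one.
\end{lem}

\begin{proof}
It is the closure of an increasing union of RFD algebras, and so is quasidiagonal.

Consider an operation (R). Put $s=2z-1$ and $a_0=(a-\varepsilon)_+-(a+\varepsilon)_-$. For each allowed pair, $sa_0=a_0s=|a_0|$. Hence $a_0+\varepsilon s=s(|a_0|+\varepsilon)$ is self-adjoint and invertible, and it lies within $2\varepsilon$ of $a$.

Consider an operation (S). Here $z$ is unitary. For each allowed pair, $x$ and $z|x|$ agree on the spectral subspace of $|x|$ for $[\varepsilon,\infty)$. On its orthogonal complement both have norm at most $\varepsilon$. So the invertible element $z(|x|+\varepsilon)$ lies within $3\varepsilon$ of $x$.

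The schedule now gives both density statements.
\end{proof}

\begin{lem}
Each of $B$ and $A$ is simple and has a unique tracial state.
\end{lem}

\begin{proof}
After an operation (L), the ideal generated by $b$ contains $(0,\sigma(b))$. It therefore contains $f$, the equivalent projection $e$, and the unit. After an operation (T), the image of $b$ is non-zero in every fibre, so it is again full.

A non-zero closed ideal of the limit contains a positive element of norm one from some finite stage. One of the scheduled elements $h$ lies at distance less than $\frac12$ from it. Then $(h-\frac12)_+$ belongs to the ideal and is full. This proves simplicity.

In (L), every tracial state $\tau$ of the new algebra has $\tau(e)=\tau(f)=\frac12$. Thus
\[
\tau(x,\sigma(x))=\tfrac12\bigl(2\tau(x,0)+\operatorname{tr}\sigma(x)\bigr),
\]
where $\operatorname{tr}$ is the normalised trace. So (L) is halving. The same is true of (T), whose two summands have equal rank. Apply Lemma 2.3.
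\end{proof}

\begin{lem}
In each of $\K_0B$ and $\K_0A$, the image $g$ of $g_1$ is not positive, while $2g$ is positive and non-zero.
\end{lem}

\begin{proof}
The class $2g$ is positive because $2g_1$ is, and the trace takes the value $2/3$ on it. It remains to show that the image $g_n$ of $g_1$ is not positive at any finite stage.

Suppose that $g_n\in\K_0B_n$ is not positive. By Lemma 4.1 it remains so after (R), and also after (S), where $e=f$. Suppose that it becomes positive after (L). The representation $\sigma$ restricts to a representation of $C_1$, so $\sigma_*(g_n)=r/3$. Lemma 4.1 provides $j\in\mathbb Z$ such that
\[
(g_n-j[1],\ r/3+jr)\ge0\quad\text{in }\K_0B_n\oplus\mathbb Z .
\]
The second coordinate forces $j\ge0$. The first then gives $g_n\ge j[1]\ge0$, a contradiction.

For $A$ we show that $\ex(g_n)\ge1$ for all $n$. Operation (T) forms the external sum of $g_n$ with $d[\xi]$. The Euler class of $d$ copies of $\xi$ over $\mathbb{CP}^d$ is non-zero, so by (1) the value of $\ex$ is unchanged. A non-trivial operation (C) forms the external sum of $k$ copies of $g_n$ and adds a trivial bundle of rank $md$. Hence
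\[
\ex(g_{n+1})=k\ex(g_n)-md\ge k-md=1 .\qedhere
\]
\end{proof}

This proves Theorem 1.1.

\begin{lem}
The algebra $A$ has stable rank one.
\end{lem}

\begin{proof}
It suffices to show that, after an operation (C) for a non-invertible $x$, the element $\phi_n(x)$ is a limit of invertibles. Note that the closure of the invertibles is closed under multiplication.

Write $x(y)=\alpha(1-e_0)\beta$, where $\alpha,\beta$ are invertible matrices and $e_0$ is a non-zero projection. The range $F$ of $e_0\otimes1_m$ is a trivial bundle of rank at least $m$. Up to invertible factors, $\phi_n(x)$ equals
\[
x_1\oplus\dots\oplus x_k\oplus0_F\oplus1=w_1w_2\cdots w_k ,
\]
where $w_i$ acts as $x_i$ on $E_i$, as zero on $F$, and as the identity on the other summands.

By the choice of $m$, the bundle $F$ contains a copy of $E_i$. Let $U$ be the symmetry of $E_i\oplus F$ which exchanges $E_i$ with this copy and fixes the rest of $F$. Then $N=(x_i\oplus0_F)U$ has square zero. So $x_i\oplus0_F$ is the limit of the invertible elements $(N+t)U$ as $t\downarrow0$. Each $w_i$ is therefore a limit of invertibles, and so is their product.
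\end{proof}

The point of this lemma is that one bundle $F$ serves all $k$ copies. This allows $k$ to be chosen after $m$, as Lemma 4.4 requires. A simple unital $\mathcal Z$-stable algebra has weakly unperforated $\K_0$-group [7], so Theorem 1.3 is proved.

\begin{proof}[Proof of Theorem 1.2]
We may assume that $G\ne0$. Suppose first that $G^+$ is generated by finitely many non-zero elements. Then $G=\mathbb Z^k/L$, the positive cone is the image of $\mathbb Z_+^k$, and $L\cap\mathbb Z_+^k=\{0\}$. By Stiemke's theorem of the alternative [14], there is a vector $\mu_0\in\mathbb Z^k$, with strictly positive entries, which is orthogonal to $L$.

Let $l_1,\dots,l_s$ be a basis of $L$. For $N$ large, the algebra $D_0=\mathrm M_N^{\oplus k}$ contains projections $e_t,f_t$ with $[f_t]-[e_t]=l_t$. Inductively, let $D_t=D_{t-1}\langle z\rangle$ for the data (U) given by $e_t$, $f_t$ and $c=0$.

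We check that these data satisfy the balancing assumption. By induction, the multiplicity vectors on $D_0$ of representations of $D_{t-1}$ are exactly the $\mu\in\mathbb Z_+^k$ orthogonal to $l_1,\dots,l_{t-1}$. A representation with multiplicity vector $\mu$ is balanced by adding one with multiplicity vector $R\mu_0-\mu$, for $R$ large.

The map $\mathbb Z^k\to\K_0D_s$ is positive and vanishes on $L$. By $s$ applications of Lemma 4.1, a vector with positive image lies in $\mathbb Z_+^k+L$. So the induced map on $G$ preserves and reflects positivity.

Now run the construction of Section 3 from $D_s$, using only the tasks (R) and (S). The proof of Lemma 4.2 shows that the limit has real rank zero and stable rank one. By Lemma 4.1, no non-positive class becomes positive. Finally, pass to the corner of a matrix algebra given by a projection representing $u$. This corner is full because $u$ is an order unit. The theorem follows in this case.

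In general, write $G^+$ as an increasing union of finitely generated submonoids $P_n$, each containing $u$ as an order unit. Let $(D^{(n)},\iota_n)$ be given by the first case for the group $P_n-P_n$ with positive cone $P_n$. Put
\[
Q=\prod D^{(n)}\Big/\bigoplus D^{(n)} .
\]
If $y=v|y|$ is invertible, then $v(|y|+\varepsilon)$ is within $\varepsilon$ of $y$, has inverse of norm at most $1/\varepsilon$, and is self-adjoint when $y$ is. It follows that $Q$ has real rank zero and stable rank one.

For $x\in G^+$ choose $m$ with $x\le mu$. For large $n$, both $x$ and $mu-x$ lie in $P_n$. By cancellation, $\iota_n(x)$ is then represented by a projection in $\mathrm M_m(D^{(n)})$. These projections define a projection $p_x$ over $Q$, and we may take $p_u=1$. Cancellation also gives $p_x\oplus p_y\sim p_{x+y}$. If $[p_x]\le[p_y]$ in $\K_0Q$, then the corresponding stable subequivalence lifts to all large $n$, so $x\le y$ in $G$.

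Take a separable unital subalgebra of $Q$ containing the entries of all the $p_x$ and of partial isometries implementing these equivalences. Enlarge it countably many times, adjoining invertible and self-adjoint invertible approximants to countable dense sets. The closure $D$ of the union has real rank zero and stable rank one, and $x\mapsto[p_x]$ extends to the required map $\iota$.
\end{proof}

We close by noting why the proof of Theorem 1.1 does not give a nuclear algebra. Step 3 of Lemma 4.1 uses direct sums of arbitrarily many representations, so $C\langle z\rangle$ cannot simply be replaced by a subhomogeneous quotient. We leave open whether a simple \emph{nuclear} $C^*$-algebra can have real rank zero, stable rank one and a $\K_0$-group which is not weakly unperforated.

\end{document}
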